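\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\title[Sewing and the Frobenius theorem]{A sewing approach to the Frobenius theorem for Sobolev vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 34A12, 58A30. Secondary 46E35, 60L99.}
\keywords{Regular Lagrangian flows; Lie bracket; sewing lemma; Frobenius theorem.}

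\begin{document}

\begin{abstract}
Let $1<p,q<\infty$. We prove that the DiPerna--Lions flows of two vector fields of class $W^{1,p}$ and $W^{1,q}$, with bounded divergence and vanishing Lie bracket, commute if $1/p+1/q\le1$. For all other exponents they need not commute, in any dimension $d\ge2$. The proof is a two-parameter sewing argument. We also find the threshold for the Frobenius theorem when the divergence is not controlled. A bounded involutive $k$-plane field of class $W^{1,p}$ has an integral manifold through almost every point if $p>k$. For $p=k$ it may have none at all, even if it is H\"older continuous with every exponent less than one.
\end{abstract}

\maketitle

\section{Introduction}

The flows of two smooth vector fields commute exactly when their Lie bracket vanishes, and the Frobenius theorem on involutive plane fields is a quick consequence. For Sobolev vector fields with bounded divergence, both conditions still have a meaning: the bracket is defined almost everywhere, and the flows are given by the theory of DiPerna and Lions \cite{DL}. Whether a vanishing bracket forces these flows to commute has been an open problem. We solve it here. For fields of class $W^{1,p}$ the answer is positive if $p\ge2$ and negative if $p<2$.

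The method comes from another subject. Magnani, Stepanov and Trevisan \cite{MST} parametrize level sets in the Heisenberg group that are too irregular to satisfy the natural ODE (see \cite{AY} for recent progress on such level sets). They replace the equation by approximate relations between finite increments, and pass from short intervals to long ones by the sewing lemma \cite{Gub,FPM}. The delicate increment is the vertical one, which in that group measures the failure of two horizontal flows to commute. We apply their idea to the commutator of two arbitrary flows, with rectangles in place of intervals.

\subsection*{Nonsmooth Frobenius theorems}
Rampazzo and Sussmann \cite{RS} proved that Lipschitz fields with vanishing bracket have commuting flows. Rigoni, Stepanov and Trevisan \cite{RST} allowed one of the two fields to be Sobolev. They also gave a counterexample among a.e.\ differentiable fields with a.e.\ unique flows, outside the Sobolev class. For two Sobolev fields, Colombo and Tione \cite{CT} showed that commutation is equivalent to the vanishing of the bracket \emph{together with} a weak differentiability property of the flows themselves. Planar fields were treated under further assumptions by Rebucci and Zizza \cite{RZ}. We know of no earlier result that derives commutation from the bracket alone for two non-Lipschitz Sobolev fields in arbitrary dimension.

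Involutive plane fields are known to be integrable when they are Lipschitz \cite{Sim} or log-Lipschitz \cite{Yao}. There are also results for linear systems with $L^p$ coefficients \cite{Mar}, and for H\"older systems that are more regular in the unknown \cite{ST}. Below these classes one cannot expect uniqueness. One may still hope for the existence of integral manifolds, as in Peano's theorem for curves.

\subsection*{A smooth view of the problem}
Let $\Phi$, $\Psi$ be the flows of smooth fields $X$, $Y$. The increment
\[
\Phi_\sigma\Psi_\tau(x)-\Psi_\tau\Phi_\sigma(x)
\]
is an integral of $[X,Y]$ over a rectangle with sides $\sigma$ and $\tau$, weighted by the differentials of the flows. These weights grow like exponentials of integrals of $|DX|$ and $|DY|$ along trajectories. Sobolev norms control only their logarithms \cite{CDL}, so the formula is of no use on a rectangle of unit size.

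\subsection*{The Sobolev problem}
We use the formula only on very small rectangles, which we then sew together in pairs. Each sewing step amplifies the errors along one edge. If $X\in W^{1,p}$, an edge of length $\sigma$ produces a noticeable amplification for a set of starting points of measure $o(\sigma^p)$. For $Y\in W^{1,q}$ the corresponding measure is $o(\tau^q)$. Since there are $1/(\sigma\tau)$ rectangles, we need both $\sigma^p\lesssim\sigma\tau$ and $\tau^q\lesssim\sigma\tau$. This can be arranged precisely when $1/p+1/q\le1$. In the borderline case the total amplification may be unbounded, but it grows more slowly than any power of the inverse mesh. A commutator estimate gains such a power.

\subsection*{Description of results}
The main result is Theorem~\ref{thm:commute}: if $X\in W^{1,p}_\loc$ and $Y\in W^{1,q}_\loc$ have bounded divergence and at most linear growth at infinity, $1/p+1/q\le1$ and $[X,Y]=0$, then their flows commute. It rests on the sewing estimate of Proposition~\ref{prop:sewing}. Theorem~\ref{thm:sharp} gives counterexamples whenever $1/p+1/q>1$, with bounded fields if $p,q<2$. As an application, any number of $W^{1,2}$ fields with bounded divergence and vanishing brackets can be integrated simultaneously (Corollary~\ref{cor:action}).

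In the last two sections we drop the bound on the divergence, and the threshold changes. An involutive $k$-plane field of class $W^{1,p}$, $p>k$, has an integral manifold through almost every point (Theorem~\ref{thm:frobenius}). On the other hand, there is an involutive hyperplane field in $\R^{k+1}$, of class $W^{1,k}$ and $C^{\alpha}$ for every $\alpha<1$, with no integral hypersurface (Theorem~\ref{thm:none}). Thus no H\"older exponent below one yields a Frobenius theorem of Peano type.

\section{Preliminaries}

\subsection*{General notation}
We write $|\cdot|$ for Euclidean norms, and $f^\eps$ for the convolution of $f$ with a standard nonnegative mollifier supported in the ball of radius $\eps$. The Lie bracket is $[X,Y]=DY\,X-DX\,Y$. Sobolev maps are always given by Borel representatives. The letter $C$ denotes constants that may change from line to line.

\subsection*{Regular Lagrangian flows}
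\begin{definition}
A vector field $X\in W^{1,p}_\loc(\R^d;\R^d)$ is \emph{$p$-admissible} if $\dive X\in L^\infty(\R^d)$ and $|X(x)|\le C|x|$ for a.e.\ $x$ outside some ball.
\end{definition}

In particular, bounded $W^{1,p}_\loc$ fields with bounded divergence are admissible. We use the following results of \cite{DL}, in the formulation of \cite{Amb}. For every $p$-admissible field, $p\ge1$, there is a map $\Phi:\R\times\R^d\to\R^d$ such that:
\begin{itemize}
\item[(i)] for a.e.\ $x$, the curve $t\mapsto\Phi_t(x)$ is a locally absolutely continuous integral curve of $X$ starting at $x$;
\item[(ii)] $(\Phi_t)_\sharp\mathcal L^d\le e^{|t|\,\|\dive X\|_\infty}\mathcal L^d$ for every $t$.
\end{itemize}
This \emph{regular Lagrangian flow} is unique up to a null set of initial points. For each $t$, the flow of $X^\eps$ at time $t$ converges to $\Phi_t$ locally in measure as $\eps\to0$. By (ii), compositions of such flows are well defined almost everywhere.

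\subsection*{Pointwise gradients}
If $B$ is a ball, $1<p<\infty$ and $f\in W^{1,p}(B)$, there is a Borel function $g:B\to[0,\infty]$ in $L^p(B)$ such that
\begin{equation}\label{eq:haj}
|f(x)-f(y)|\le\big(g(x)+g(y)\big)|x-y|\quad\text{for all }x\ne y\text{ in }B,
\end{equation}
see \cite{Haj}. (We put $g=\infty$ on the exceptional null set.) We call $g$ a \emph{pointwise gradient} of $f$. By convolution, $g^\eps$ is a pointwise gradient of $f^\eps$ on the concentric ball whose radius is smaller by $\eps$. The use of \eqref{eq:haj} to compare trajectories is due to Crippa and De Lellis \cite{CDL}.

\subsection*{Plane fields}
Let $k\ge2$, $m\ge1$, and write the points of an open set $\Omega\subseteq\R^k\times\R^m$ as $(w,z)$. A family $A=(A_1,\dots,A_k)$ of maps in $W^{1,1}_\loc\cap L^\infty_\loc(\Omega;\R^m)$ defines the plane field spanned by the vectors $\partial_{w_i}+A_i\cdot\nabla_z$. Every continuous Sobolev plane field has this form locally. We say that $A$ is \emph{involutive} if
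\begin{equation}\label{eq:inv}
\partial_{w_i}A_j-\partial_{w_j}A_i+D_zA_j\,A_i-D_zA_i\,A_j=0\quad\text{a.e., for all }i,j.
\end{equation}
A \emph{solution} for $A$ is a locally Lipschitz map $u$, defined on a nonempty open subset of $\R^k$ and with graph in $\Omega$, such that
\begin{equation}\label{eq:pfaff}
\partial_iu(w)=A_i(w,u(w))\quad\text{for a.e.\ }w\text{ and all }i.
\end{equation}
If $A$ is continuous, solutions are $C^1$, and every $C^1$ integral manifold of dimension $k$ is locally the graph of a solution.

\subsection*{The homotopy operator}
Let $U$ be the unit ball of $\R^k$. By \cite[Section 4]{IL}, there is a linear operator $T$ that lowers the degree of differential forms on $U$ by one, is bounded from $L^r$ to $W^{1,r}$ for every $1<r<\infty$, and satisfies
\begin{equation}\label{eq:homotopy}
\omega=dT\omega+Td\omega
\end{equation}
for all forms of positive degree with $\omega,d\omega\in L^r$. We apply it componentwise to $\R^m$-valued forms. If $p>k$, Morrey's inequality shows that $T$ maps bounded subsets of $L^p$ to equicontinuous families on $\bar U$, and that
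\begin{equation}\label{eq:morrey}
\|T\omega\|_\infty\le C_0\|\omega\|_{L^p(U)},\qquad C_0=C_0(k,m,p).
\end{equation}

\section{The sewing estimate}

In this section $X$ and $Y$ are smooth complete vector fields on $\R^d$, with flows $\Phi$ and $\Psi$. A \emph{staircase map} is a finite composition of maps $\Phi_r$ and $\Psi_r$, with $r\ge0$, whose times add up to at most $2$.

Fix $1<p,q<\infty$ with $1/p+1/q=1$, and set
\[
\sigma_n:=2^{-\lfloor n/p\rfloor},\qquad\tau_n:=2^{-\lceil n/q\rceil}\qquad(n\ge0).
\]
In passing from $n$ to $n+1$, exactly one of these numbers is halved and the other is unchanged. Moreover,
\begin{equation}\label{eq:scales}
\sigma_n\tau_n=2^{-n},\qquad\sigma_n^p\le2^{p-n},\qquad\tau_n^q\le2^{-n}.
\end{equation}
The increments to be sewn are
\[
K_n(x):=|\Phi_{\sigma_n}\Psi_{\tau_n}(x)-\Psi_{\tau_n}\Phi_{\sigma_n}(x)|.
\]

\begin{proposition}[Sewing estimate]\label{prop:sewing}
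Assume that $|\dive X|,|\dive Y|\le\Lambda$, and let $B$, $B'$ be balls such that every staircase map sends $B$ into $B'$. Let $g$, $h$ be bounded pointwise gradients of $X$, $Y$ on $B'$. Suppose that $|DX|,|DY|\le\ell$ on $B'$, and let $N$ satisfy $\ell\sigma_N\le1$ and $\ell\tau_N\le1$. Then there are Borel functions $M,S:B\to[0,\infty)$ such that $K_0\le e^MS$ on $B$,
\begin{equation}\label{eq:S}
\int_BS\le C\int_{B'}|[X,Y]|,
\end{equation}
and, for every $\lambda>0$,
\begin{equation}\label{eq:M}
\int_BM\le C\lambda+CN\Big(\|(g-\lambda)_+\|_{L^p(B')}+\|(h-\lambda)_+\|_{L^q(B')}\Big).
\end{equation}
The constant $C$ depends only on $p$, $\Lambda$ and $B$.
\end{proposition}

\begin{proof}
By Liouville's formula, for every staircase map $P$ and every Borel $f\ge0$,
\begin{equation}\label{eq:compr}
\int_Bf(Px)\,dx\le e^{2\Lambda}\int_{B'}f.
\end{equation}

\emph{Subdivision.} Let $Q_n:=\Phi_{\sigma_{n+1}}$ if $\sigma_{n+1}=\sigma_n/2$, and $Q_n:=\Psi_{\tau_{n+1}}$ otherwise. Define lists of maps by letting $\cP_0$ consist of the identity, and $\cP_{n+1}$ of the maps $P$ and $Q_n\circ P$ with $P\in\cP_n$. Thus $\cP_n$ has $2^n$ entries. Each of them uses $\Phi$ for a total time at most $1-\sigma_n$, and $\Psi$ for a total time at most $1-\tau_n$. Consequently, all the points that occur below are images of a point $x\in B$ under staircase maps.

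Let $y=Px$ with $P\in\cP_n$. Suppose that the first side is halved, and write $\sigma=\sigma_{n+1}$, $\tau=\tau_{n+1}$. Inserting the point $\Phi_\sigma\Psi_\tau\Phi_\sigma(y)$, we get
\[
K_n(y)\le\big|\Phi_\sigma(\Phi_\sigma\Psi_\tau y)-\Phi_\sigma(\Psi_\tau\Phi_\sigma y)\big|+K_{n+1}(\Phi_\sigma y).
\]
By \eqref{eq:haj} and Gronwall's lemma, the first term is at most $e^{a_n(y)}K_{n+1}(y)$, where
\[
a_n(y):=\int_0^\sigma\Big(g(\Phi_r\Phi_\sigma\Psi_\tau y)+g(\Phi_r\Psi_\tau\Phi_\sigma y)\Big)\,dr.
\]
If the second side is halved, we exchange the roles of $(\Phi,\sigma,g)$ and $(\Psi,\tau,h)$. In both cases,
\begin{equation}\label{eq:step}
K_n(y)\le e^{a_n(y)}K_{n+1}(y)+K_{n+1}(Q_ny).
\end{equation}
Now set
\[
S_n(x):=\sum_{P\in\cP_n}K_n(Px),\qquad M_n(x):=\max_{P\in\cP_n}a_n(Px).
\]
Summing \eqref{eq:step} gives $S_n\le e^{M_n}S_{n+1}$. Hence $K_0\le e^MS$ with $S:=S_N$ and $M:=\sum_{n<N}M_n$.

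\emph{Proof of \eqref{eq:M}.} Consider a step at which the first side is halved. Let $a_n'$ be defined as $a_n$, with $(g-\lambda)_+$ in place of $g$, so that $a_n\le2\lambda\sigma_{n+1}+a_n'$. Minkowski's inequality and \eqref{eq:compr} give
\[
\|a_n'\circ P\|_{L^p(B)}\le C\sigma_{n+1}\|(g-\lambda)_+\|_{L^p(B')}\quad\text{for }P\in\cP_n.
\]
We bound the maximum over $P$ by the $\ell^p$ norm. By \eqref{eq:scales},
\[
\int_B\max_{P\in\cP_n}(a_n'\circ P)^p\le C\,2^n\sigma_{n+1}^p\|(g-\lambda)_+\|^p_{L^p(B')}\le C\|(g-\lambda)_+\|^p_{L^p(B')}.
\]
By H\"older's inequality,
\[
\int_BM_n\le C\lambda\sigma_{n+1}+C\|(g-\lambda)_+\|_{L^p(B')}.
\]
At the other steps the same bound holds with $\tau_{n+1}$, $h$, $q$. Since $\sum_n(\sigma_n+\tau_n)<\infty$, summation yields \eqref{eq:M}.

\emph{Proof of \eqref{eq:S}.} Write $\sigma=\sigma_N$, $\tau=\tau_N$, and let $y=Px$ with $P\in\cP_N$. For $r\in[0,\sigma]$ put
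\[
v_r(t):=D\Psi_t(\Phi_ry)\,X(\Phi_ry)-X(\Psi_t\Phi_ry).
\]
Then $v_r(0)=0$ and
\[
v_r'(t)=DY(\Psi_t\Phi_ry)\,v_r(t)+[X,Y](\Psi_t\Phi_ry).
\]
As $\ell\tau\le1$, this gives $|v_r(\tau)|\le e\int_0^\tau|[X,Y]|(\Psi_t\Phi_ry)\,dt$. The curve $r\mapsto\Phi_{\sigma-r}\Psi_\tau\Phi_ry$ joins $\Phi_\sigma\Psi_\tau y$ to $\Psi_\tau\Phi_\sigma y$, with velocity $D\Phi_{\sigma-r}(\Psi_\tau\Phi_ry)\,v_r(\tau)$. As $\ell\sigma\le1$, we obtain
\[
K_N(y)\le e^2\int_0^\sigma\!\!\int_0^\tau|[X,Y]|(\Psi_t\Phi_ry)\,dt\,dr.
\]
Integrate in $x$, use \eqref{eq:compr}, and sum over the $2^N=1/(\sigma\tau)$ entries of $\cP_N$.
\end{proof}

\section{Commutation of flows}

We apply the sewing estimate to mollified fields. Their bracket does not vanish, but it is small enough to absorb the factor $e^M$.

\begin{theorem}[Commutation]\label{thm:commute}
Let $1<p,q<\infty$ with $1/p+1/q\le1$. Let $X$ be $p$-admissible and $Y$ be $q$-admissible on $\R^d$, with regular Lagrangian flows $\Phi$ and $\Psi$. If $[X,Y]=0$ a.e., then for all $s,t\in\R$,
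\[
\Phi_s\circ\Psi_t=\Psi_t\circ\Phi_s\quad\text{a.e.\ in }\R^d.
\]
\end{theorem}

\begin{proof}
Lowering $q$, we may assume that $1/p+1/q=1$. Replacing $X$, $Y$ by $sX$, $tY$, we may assume that $s=t=1$.

For $0<\eps<1/2$, let $\Phi^\eps$, $\Psi^\eps$ be the flows of $X^\eps$, $Y^\eps$. The bounds on the divergence and on the growth of these fields are uniform in $\eps$. Fix a ball $B$. By the growth bound, there is a ball $B'$, independent of $\eps$, that contains the images of $B$ under all the staircase maps of $\Phi^\eps$, $\Psi^\eps$. Let $B''$ be the concentric ball whose radius is larger by $1$. Take pointwise gradients $g\in L^p(B'')$ of $X$ and $h\in L^q(B'')$ of $Y$. Constants below do not depend on $\eps$ or $\lambda$.

\emph{The mollified bracket.} We argue as in \cite{DL,CET}. With $\rho_\eps$ denoting the mollifier,
\[
(DY\,X)^\eps(x)-DY^\eps(x)X^\eps(x)=\int\rho_\eps(y)\,DY(x-y)\big(X(x-y)-X^\eps(x)\big)\,dy.
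\]
For $|y|\le\eps$ we have $\|X(\cdot-y)-X^\eps\|_{L^p(B')}\le2\eps\|DX\|_{L^p(B'')}$. By H\"older's inequality, the left-hand side above has norm at most $C\eps$ in $L^1(B')$. The same holds with $X$ and $Y$ exchanged. Since $DY\,X=DX\,Y$, it follows that
\begin{equation}\label{eq:bracket}
\int_{B'}|[X^\eps,Y^\eps]|\le C\eps.
\end{equation}

\emph{Sewing.} We have $|DX^\eps|,|DY^\eps|\le C\eps^{-d}$ on $B'$. Therefore Proposition~\ref{prop:sewing} applies, with the pointwise gradients $g^\eps$, $h^\eps$ and some $N\le C\log(1/\eps)$. Call $M_\eps$, $S_\eps$ the resulting functions. Jensen's inequality gives $(g^\eps-\lambda)_+\le((g-\lambda)_+)^\eps$, and likewise for $h$. Hence \eqref{eq:M} implies
\[
\limsup_{\eps\to0}\frac1{\log(1/\eps)}\int_BM_\eps\le C\Big(\|(g-\lambda)_+\|_{L^p(B'')}+\|(h-\lambda)_+\|_{L^q(B'')}\Big).
\]
Letting $\lambda\to\infty$, we see that the left-hand side is zero. Also, $\int_BS_\eps\le C\eps$ by \eqref{eq:S} and \eqref{eq:bracket}. By Chebyshev's inequality, outside a subset of $B$ whose measure tends to zero,
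\[
M_\eps\le\tfrac14\log(1/\eps)\quad\text{and}\quad S_\eps\le\eps^{1/2}.
\]
At such points, $|\Phi_1^\eps\Psi_1^\eps-\Psi_1^\eps\Phi_1^\eps|\le\eps^{1/4}$.

\emph{Passage to the limit.} It remains to check that $\Phi^\eps_1\Psi^\eps_1\to\Phi_1\Psi_1$ in measure on $B$, the other composition being symmetric. Given $\delta>0$, Lusin's theorem provides a continuous map $F$ on $\R^d$ that agrees with $\Phi_1$ outside a set of measure $\delta$. Write
\[
\Phi^\eps_1\Psi^\eps_1-\Phi_1\Psi_1=(\Phi_1^\eps-\Phi_1)\circ\Psi_1^\eps+(\Phi_1-F)\circ\Psi_1^\eps+(F\Psi_1^\eps-F\Psi_1)+(F-\Phi_1)\circ\Psi_1.
\]
The first term tends to zero in measure by \eqref{eq:compr}, and the third by the continuity of $F$. The other two vanish outside a set of measure $C\delta$. Since $\delta$ and $B$ are arbitrary, the proof is complete.
\end{proof}

\begin{corollary}[Simultaneous integration]\label{cor:action}
Let $X_1,\dots,X_k$ be $2$-admissible fields on $\R^d$, with flows $\Phi^1,\dots,\Phi^k$, and let $[X_i,X_j]=0$ a.e.\ for all $i,j$. Then, for a.e.\ $x$, the map
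\[
u_x(w):=\Phi^1_{w_1}\circ\dots\circ\Phi^k_{w_k}(x)
\]
belongs to $W^{1,2}_\loc(\R^k;\R^d)$ and satisfies $\partial_iu_x=X_i(u_x)$ a.e., for every $i$.
\end{corollary}

\begin{proof}
Let $u^i_x$ be the same composition, reordered so that $\Phi^i$ is applied last. By Theorem~\ref{thm:commute}, property (ii) and Fubini's theorem, for a.e.\ $x$ we have $u_x^i=u_x$ a.e.\ in $\R^k$. For a.e.\ $x$, the map $u^i_x$ is absolutely continuous on almost every line parallel to $e_i$, with derivative $X_i(u^i_x)$. Finally, the growth bound and (ii) show that $u_x(w)$ and $X_i(u_x(w))$ are locally square integrable in $(w,x)$. The conclusion follows from the characterization of Sobolev maps on lines.
\end{proof}

\section{Sharpness of the exponents}

The counterexample is based on Nelson's example of two operators on the Riemann surface of the square root \cite[Section VIII.5]{Reed}. We flatten that surface by a chart with constant Jacobian, whose homogeneity is adapted to $p$ and $q$.

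\begin{theorem}[Failure of commutation]\label{thm:sharp}
Let $d\ge2$ and $1\le p,q<\infty$ with $1/p+1/q>1$. There are divergence-free fields $X$ and $Y$ on $\R^d$, respectively $p$-admissible and $q$-admissible, with the following properties. The products $DY\,X$ and $DX\,Y$ are locally integrable and equal a.e., and for all $s,t>0$,
\[
\Phi_s\circ\Psi_t\ne\Psi_t\circ\Phi_s\quad\text{on a set of positive measure.}
\]
If $p,q<2$, both fields can be chosen bounded.
\end{theorem}

\begin{proof}
Let first $d=2$. Choose $c$ with $2-2/q<c<2/p$, taking $c=1$ if $p,q<2$. Note that $0<c<2$. Define a smooth increasing function $\varphi:\R\to\R$ by
\[
\varphi(\theta)+\tfrac{c-1}2\sin2\varphi(\theta)=2\theta.
\]
Then $\varphi(\theta+\pi)=\varphi(\theta)+2\pi$ and $\varphi'\,(c\cos^2\varphi+(2-c)\sin^2\varphi)=2$. In polar coordinates, put
\[
H=(H_1,H_2):=\big(r^c\cos\varphi(\theta),\ r^{2-c}\sin\varphi(\theta)\big).
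\]
This is a smooth two-sheeted covering of $\R^2\setminus\{0\}$ by itself, with $H(-x)=H(x)$ and $\det DH=2$. Set
\[
X:=\tfrac12(\partial_2H_2,-\partial_1H_2),\qquad Y:=\tfrac12(-\partial_2H_1,\partial_1H_1).
\]
We have $DH\,X=e_1$ and $DH\,Y=e_2$, so $[X,Y]=0$ away from the origin.

The two fields are homogeneous of degrees $1-c$ and $c-1$, both in $(-1,1)$. Hence they grow sublinearly, and their distributional derivatives have no mass at the origin. In particular they are divergence-free. The derivatives have degrees $-c$ and $c-2$, so $X\in W^{1,p}_\loc$ and $Y\in W^{1,q}_\loc$ by the choice of $c$. The products $DY\,X$ and $DX\,Y$ have degree $-1$ and are locally integrable. If $c=1$, the fields are bounded.

For $H_2(x)\ne0$, the trajectory of $X$ from $x$ is the lift of the line $s\mapsto H(x)+se_1$. These lifts define an area-preserving flow on an open set of full measure, which by uniqueness is $\Phi$. The same holds for $\Psi$, with vertical lines. Suppose now that $H(x)\in(-s,0)\times(-t,0)$. The points $\Phi_s\Psi_t(x)$ and $\Psi_t\Phi_s(x)$ are the endpoints of the lifts of the two halves of the boundary of a rectangle surrounding the origin. They therefore lie on different sheets:
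\[
\Phi_s\Psi_t(x)=-\Psi_t\Phi_s(x)\ne0.
\]
The set of such $x$ has area $st$.

If $d>2$, multiply $X$ and $Y$ by a smooth compactly supported function of the last $d-2$ variables, equal to $1$ on a ball.
\end{proof}

\begin{remark}[On bounded fields]
For $p=q$, the threshold $p=2$ is thus sharp also among bounded fields. If $\max\{p,q\}\ge2$, one of the fields in the example is unbounded near the singular set. We do not claim sharpness among bounded fields in that range.
\end{remark}

\section{Existence of integral manifolds}

A plane field has no preferred frame, so a bound on the divergence is not an intrinsic assumption. In this section we dispense with it, by a different argument. As in \cite{MST}, we look for a fixed point of an integral operator. The absorption step at the end is of the kind used for connections and linear Pfaff systems \cite{Uhl,Mar}. The main point is to obtain a family of graphs that is evenly spread in space, before knowing that any of them is a solution.

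Below, $B_R$ is the ball of radius $R$ about the origin in $\R^m$, and $U$ is the unit ball of $\R^k$.

\begin{lemma}[Small gradients]\label{lem:small}
Let $p>k$ and $L>0$. There are $R>1$ and $C$, depending only on $k,m,p,L$, with the following property. Let $A$ be involutive and of class $W^{1,p}$ in a neighbourhood of $\bar U\times\bar B_R$, with $|A|\le L$. Let $g\ge|DA|$ be a pointwise gradient of $A$ on $U\times B_R$. Then, outside a set of measure at most $C\int_{U\times B_R}g^p$, every point of $U\times B_1$ lies on the graph of a solution $u\in W^{2,p}(U;\R^m)$.
\end{lemma}

\begin{proof}
Set $L_0:=C_0L\,\mathcal L^k(U)^{1/p}$, $L_1:=\sqrt m\,L_0$ and $R:=1+2L_1$. The number $\eta=\eta(k,m,p)>0$ will be chosen small.

\emph{The operator and its extension.} Let
\[
\cG:=\big\{u\in C(\bar U;\R^m):\ \|u\|_\infty<R,\ \|g(\cdot,u)\|_{L^p(U)}\le\eta\big\}.
\]
For $u\in\cG$, define $\omega_u:=\sum_iA_i(\cdot,u)\,dw_i$ and $\cT u:=T\omega_u$. The functions $\cT u$ are equicontinuous and bounded by $L_0$. By \eqref{eq:haj} and \eqref{eq:morrey},
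\[
\|\cT u-\cT v\|_\infty\le2C_0\eta\|u-v\|_\infty\quad\text{for }u,v\in\cG.
\]
We extend $\cT$ to all of $C(\bar U;\R^m)$ by McShane's formula: the $l$-th component of $\cT u(w)$ is
\[
\inf_{v\in\cG}\big\{(\cT v(w))^l+2C_0\eta\|u-v\|_\infty\big\},
\]
truncated to $[-L_0,L_0]$. (If $\cG$ is empty, let $\cT=0$.) By equicontinuity, $\cT u$ is continuous. It is bounded by $L_1$, and the extended operator is $1/4$-Lipschitz provided that $2\sqrt m\,C_0\eta\le1/4$.

\emph{A family of fixed points.} For each $z\in\R^m$, there is a unique $u_z$ with $u_z=z+\cT u_z$, and $\|u_z-u_{z'}\|_\infty\le\frac43|z-z'|$. Thus, for each $w$, the map $z\mapsto u_z(w)$ differs from the identity by a $1/3$-Lipschitz map bounded by $L_1$. It follows that
\[
\Theta(w,z):=(w,u_z(w))
\]
is a homeomorphism of $U\times\R^m$ that changes Lebesgue measure by bounded factors. With $Z:=B_{1+L_1}$, we have $U\times B_1\subseteq\Theta(U\times Z)$, and $\|u_z\|_\infty<R$ for $z\in Z$. Moreover,
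\[
\int_Z\|g(\cdot,u_z)\|^p_{L^p(U)}\,dz\le C\int_{U\times B_R}g^p.
\]
Let $Z':=\{z\in Z:u_z\notin\cG\}$. By Chebyshev's inequality, $\Theta(U\times Z')$ has measure at most $C\eta^{-p}\int g^p$. So it suffices to prove that $u_z$ is a $W^{2,p}$ solution for a.e.\ $z\in Z\setminus Z'$.

\emph{The fixed points are solutions.} We use again that $\Theta$ changes measure by bounded factors. For a.e.\ $z\in Z$, identity \eqref{eq:inv} holds at $(w,u_z(w))$ for a.e.\ $w$. Also, along a suitable sequence $\eps\to0$, for a.e.\ $z\in Z$,
\[
A^\eps(\cdot,u_z)\to A(\cdot,u_z),\qquad DA^\eps(\cdot,u_z)\to DA(\cdot,u_z)\quad\text{in }L^p(U).
\]
Fix such a point $z\notin Z'$, and write $u=u_z$, $\omega=\omega_u$. Since $u=z+T\omega$ and $\omega$ is bounded, $u\in W^{1,r}$ for all $r<\infty$. Choose $p_1\in(k,p)$. Passing to the limit in the chain rule for $A^\eps(\cdot,u)$, we find
\begin{equation}\label{eq:chain}
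\partial_i\omega_j=(\partial_{w_i}A_j)(\cdot,u)+D_zA_j(\cdot,u)\,\partial_iu\quad\text{in }L^{p_1}(U).
\end{equation}
Let $\xi:=\omega-du$. By \eqref{eq:homotopy}, $\xi=Td\omega$. Since $d\omega\in L^{p_1}$, the form $\xi$ is bounded. Substituting $\partial_iu=A_i(\cdot,u)-\xi_i$ in \eqref{eq:chain} and using \eqref{eq:inv}, we get
\[
\partial_i\omega_j-\partial_j\omega_i=D_zA_i(\cdot,u)\,\xi_j-D_zA_j(\cdot,u)\,\xi_i.
\]
Hence $|d\omega|\le C_1g(\cdot,u)|\xi|$ with $C_1=C_1(k)$, and \eqref{eq:morrey} gives $\|\xi\|_\infty\le C_0C_1\eta\|\xi\|_\infty$. If $C_0C_1\eta<1$, then $\xi=0$, which is \eqref{eq:pfaff}. In particular $du$ is bounded, and \eqref{eq:chain} shows that $u\in W^{2,p}$.
\end{proof}

\begin{theorem}[Frobenius theorem]\label{thm:frobenius}
Let $p>k$, and let $A\in W^{1,p}_\loc\cap L^\infty_\loc(\Omega)$ be involutive. Then, for a.e.\ $(w_0,z_0)\in\Omega$, there is a solution $u$ defined near $w_0$, of class $W^{2,p}$ and hence $C^1$, with $u(w_0)=z_0$.
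\end{theorem}

\begin{proof}
It is enough to work in a ball compactly contained in $\Omega$. There we may assume that $|A|\le L$, and that $A$ has a pointwise gradient $g\in L^p$ with $g\ge|DA|$. Let $E$ be the set of points of this ball at which the conclusion fails, and let $x_0$ be a Lebesgue point of $g^p$.

The field $A(x_0+\varrho\,\cdot)$ is involutive, and its solutions are the rescaled solutions for $A$. It has the pointwise gradient $\varrho\,g(x_0+\varrho\,\cdot)$, whose $L^p$ norm on $U\times B_R$ tends to zero with $\varrho$. By Lemma~\ref{lem:small}, the outer measure of $E$ has density zero at $x_0$. This holds for a.e.\ $x_0$, so $E$ is null by the Lebesgue density theorem for outer measure.
\end{proof}

\section{Involutive fields without integral manifolds}

We show that Theorem~\ref{thm:frobenius} fails for $p=k$. The idea is to insert arbitrarily small obstacles, around which the leaves have nontrivial monodromy. A dense set of branch points plays a similar role in Wermer's polynomial hull without analytic discs \cite{Wer}.

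Here $m=1$, and we regard $A$ as a $1$-form in $w$ depending on $z$. For $0<\alpha<1$, let $\|A\|_\alpha$ be the sum of the norms of $A$ in $W^{1,k}(\R^{k+1})$ and $C^\alpha(\R^{k+1})$, the latter including the supremum norm. Let $\cA$ be the class of compactly supported $A$ such that:
\begin{itemize}
\item $\|A\|_\alpha<\infty$ for all $\alpha<1$;
\item $A$ is smooth and involutive outside $\Sigma_A\times\R$, where $\Sigma_A\subseteq\R^k$ is a finite union of $(k-2)$-spheres (pairs of points, if $k=2$).
\end{itemize}
Given an open ball $B\subseteq\R^k$ and $R>0$, we say that $A$ \emph{blocks} $(B,R)$ if it has no solution $u$ on $B$ with $|u|\le R$.

\begin{lemma}[Obstacles]\label{lem:obstacle}
For all $B$, $R$, $\alpha\in(0,1)$ and $\eps>0$, there is $G\in\cA$, supported in $B\times\R$, that blocks $(B,R)$ and satisfies $\|G\|_\alpha<\eps$.
\end{lemma}

\begin{proof}
\emph{A closed form and a weight.} Write $w=(w',w_k)$ and $f(w):=|w'|^2-\frac14+iw_k$. The zero set $\Sigma_0$ of $f$ is a $(k-2)$-sphere, on which $Df$ has rank two. For $|w|>1/2$, the value $f(w)$ is not in $(-\infty,0]$, so its principal argument $\operatorname{Arg}f$ is smooth there. Take $\chi\in C_c^\infty(U;[0,1])$ with $\chi=1$ for $|w|\le3/4$, and set
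\[
\vartheta_0:=\operatorname{Im}(df/f)-d\big((1-\chi)\operatorname{Arg}f\big),\qquad E_0:=\chi\,e^{-1/|f|^2}+1-\chi.
\]
The form $\vartheta_0$ is smooth and closed off $\Sigma_0$, and has period $\pm2\pi$ on small circles linking $\Sigma_0$. The function $E_0$ is smooth, positive off $\Sigma_0$, and vanishes to infinite order on $\Sigma_0$. Outside the support of $\chi$ we have $\vartheta_0=0$ and $E_0=1$.

Let $\kappa\in(0,1)$. A point has zero $k$-capacity in $\R^k$. So there are $\eta>0$ and a smooth $E_1:\R^k\to[\kappa,1]$, equal to $\kappa$ on $\eta U$ and to $1$ outside a compact subset of $U$, with $\int|\nabla E_1|^k\le\kappa^k$. Let $E(w):=E_1(w)E_0(w/\eta)$, let $\vartheta$ be the pullback of $\vartheta_0$ under $w\mapsto w/\eta$, and let $\Sigma:=\eta\Sigma_0$. By scale invariance,
\begin{equation}\label{eq:energy}
\int_{\R^k}\big(|\nabla E|^k+E^k|\vartheta|^k\big)\le C(k)\,\kappa^k.
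\end{equation}
Choose three disjoint closed balls $D_0,D_1,D_2\subseteq B$. We transplant $E$, $\vartheta$, $\Sigma$ from $U$ to each $D_l$ by a similarity, which preserves \eqref{eq:energy}. We keep the same names on each $D_l$.

\emph{Definition of $G$.} Fix $\psi\in C_c^\infty((-2,2))$ with $\psi(\zeta)=\zeta$ on $[-1,1]$. Fix also a smooth function $V$ that is positive on $(-1,1)$ and zero elsewhere. For $\delta_0\in(0,1)$, put $\delta:=\delta_0E^k$. For $w\in D_l\setminus\Sigma$, define
\[
G(w,z):=\sum_c\Big[\psi\Big(\frac{z-c}{\delta}\Big)\,d\delta+\delta\,V\Big(\frac{z-c}{\delta}\Big)\,\vartheta\Big],
\]
where $c$ runs over the points of $4\delta_0(\mathbb Z+l/3)$ with $|c|\le R+1$. Set $G=0$ for all other $w$. The term indexed by $c$ is supported in $\{|z-c|<2\delta\}$, so the terms have disjoint supports.

Consider one term, and put $\zeta=(z-c)/\delta$. Where $|\zeta|<1$,
\begin{equation}\label{eq:local}
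dz-G=\delta\,\big(d\zeta-V(\zeta)\vartheta\big)=\delta\,V(\zeta)\,\big(dI(\zeta)-\vartheta\big),\qquad I(\zeta):=\int_0^\zeta\frac{dy}{V(y)}.
\end{equation}
This is a nonzero multiple of a closed form, so $G$ is involutive there. Where $|\zeta|>1$, the term equals $\psi((z-c)/\delta)\,d\delta$, and both $d_wG$ and $G\wedge\partial_zG$ vanish. By continuity, $G$ is involutive off the three spheres.

\emph{Estimates.} Let $\Gamma:=1+1/\dist(\cdot,\Sigma)$. In this paragraph, constants may depend on $E$ and $\vartheta$, but not on $\delta_0$. We have
\[
|\nabla\delta|\le C\delta\Gamma^3,\quad|\nabla^2\delta|\le C\delta\Gamma^6,\quad|\vartheta|\le C\Gamma,\quad|\nabla\vartheta|\le C\Gamma^2,
\]
and $\delta\le C_N\delta_0\Gamma^{-N}$ for every $N$. Therefore
\[
|G|\le C\delta\Gamma^3\le C\delta_0,\qquad|\nabla_wG|\le C\delta\Gamma^6\le C\delta_0,\qquad|\partial_zG|\le C\Gamma^3.
\]
Thus $G$ is continuous, and Lipschitz in $w$ with constant $C\delta_0$. For every $\beta<1$, its $\beta$-H\"older seminorm in $z$ is at most
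\[
C\sup_w\,(\delta\Gamma^3)^{1-\beta}\Gamma^{3\beta}\le C_\beta\,\delta_0^{1-\beta}.
\]

For the $L^k$ norm of $\partial_zG$ we need a sharper bound. There are at most $C(R+1)/\delta_0$ terms. Each is supported in a $z$-interval of length $4\delta$, on which $|\partial_zG|\le C(|\nabla E|/E+|\vartheta|)$, with $C$ depending only on $k$, $\psi$, $V$. By \eqref{eq:energy},
\[
\int|\partial_zG|^k\le C(k,\psi,V)\,(R+1)\,\kappa^k.
\]
Since $G$ is smooth on almost every coordinate line, $G\in W^{1,k}$. Hence $G\in\cA$. Choosing first $\kappa$ and then $\delta_0$ small, we obtain $\|G\|_\alpha<\eps$.

\emph{$G$ blocks $(B,R)$.} Suppose that $u$ is a solution on $B$ with $|u|\le R$. On the connected set $B\setminus(D_0\cup D_1\cup D_2)$ it equals a constant $z_0$. The three families of centres together have spacing $4\delta_0/3$. So $|z_0-c|<\delta_0$ for some $l$ and some centre $c$ used on $D_l$.

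On the connected set $D_l\setminus\Sigma$, let $\zeta:=(u-c)/\delta$. Then $|\zeta|<1$ on $\partial D_l$. As long as $|\zeta|<1$, formula \eqref{eq:local} gives $d(I\circ\zeta)=\vartheta$. The function $I$ is unbounded near $\pm1$, so $\zeta$ cannot reach $\pm1$ along any smooth path in $D_l\setminus\Sigma$. Thus $I\circ\zeta$ is a primitive of $\vartheta$ on all of $D_l\setminus\Sigma$. This contradicts the nonzero period of $\vartheta$.
\end{proof}

\begin{theorem}[Nonexistence]\label{thm:none}
For every $k\ge2$, there is an involutive $A:\R^{k+1}\to\R^k$ that belongs to $W^{1,k}(\R^{k+1})$ and to $C^\alpha(\R^{k+1})$ for every $\alpha<1$, and has no solution on any open subset of $\R^k$.
\end{theorem}

\begin{proof}
\emph{Inserting an obstacle.} Let $A\in\cA$, and let $B$, $R$, $\alpha$, $\eps$ be given. We claim that some $A'\in\cA$ blocks $(B,R)$ and satisfies $\|A'-A\|_\alpha<\eps$.

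Choose a ball $B_*$ whose closure lies in $B\setminus\Sigma_A$. The classical Frobenius theorem gives a smooth function $F$ on $\bar B_*\times\R$ with $d_wF=A(w,F)$, and $F(w,\zeta)=\zeta$ when $w$ is the centre of $B_*$. We have $\partial_\zeta F>0$, and $F(w,\zeta)=\zeta$ for large $|\zeta|$. Thus $(w,\zeta)\mapsto(w,F(w,\zeta))$ is a diffeomorphism of $\bar B_*\times\R$. There is $R'$ such that $|F(w,\zeta)|\le R$ implies $|\zeta|\le R'$.

Take $G$ from Lemma~\ref{lem:obstacle}, blocking $(B_*,R')$. Define $A':=A$ outside $B_*\times\R$, and
\[
A'(w,F(w,\zeta)):=A(w,F(w,\zeta))+\partial_\zeta F(w,\zeta)\,G(w,\zeta)\quad\text{for }w\in B_*.
\]
Over $B_*$, the plane field of $A'$ is the image of that of $G$ under the diffeomorphism. Hence $A'\in\cA$, and $F(\cdot,v)$ is a solution for $A'$ if and only if $v$ is a solution for $G$. So $A'$ blocks $(B,R)$. Finally, $\|A'-A\|_\alpha\le C\|G\|_\alpha$ with $C$ independent of $G$, which proves the claim.

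\emph{Stability.} If $A\in\cA$ blocks $(B,R)$, then so does every continuous field that is uniformly close enough to $A$. Otherwise, we would have solutions on $B$, bounded by $R$, for a sequence of fields converging uniformly to $A$. They would be uniformly Lipschitz, and by the Arzel\`a--Ascoli theorem a subsequence would converge to a solution for $A$.

\emph{Iteration.} List the balls of $\R^k$ with rational centre and radius as $(B^j)_{j\ge1}$, each appearing infinitely often. Starting from $A^0=0$ and $\eps_0=1$, the previous steps give $A^j\in\cA$ and $\eps_j\in(0,\eps_{j-1}]$ such that:
\begin{itemize}
\item $\|A^j-A^{j-1}\|_{j/(j+1)}\le2^{-j}\eps_{j-1}$;
\item every continuous field within uniform distance $\eps_j$ of $A^j$ blocks $(B^j,j)$.
\end{itemize}
The sequence converges to some $A$, in $W^{1,k}$ and in $C^\alpha$ for every $\alpha<1$. Identity \eqref{eq:inv} passes to the limit. Since $\sup|A-A^j|\le\eps_j$, the field $A$ blocks $(B^j,j)$ for all $j$. But a solution for $A$ would be defined and bounded by $j$ on some $B^j$. Hence there is none.
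\end{proof}

\begin{remark}[On the role of the divergence]
Adding variables $z^2,\dots,z^m$, with zero coefficients, gives examples of class $W^{1,k}_\loc$ in every codimension. The fields $\partial_{w_i}+A_i\partial_z$ are bounded, lie in $W^{1,2}_\loc$, and have vanishing brackets. So the bound on the divergence cannot be removed from Corollary~\ref{cor:action}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Amb} L. Ambrosio, \emph{Transport equation and Cauchy problem for $BV$ vector fields}, Invent. Math. 158 (2004).

\bibitem{AY} G. Antonelli and R. Young, \emph{Area of H\"older curves and coarea formula on the Heisenberg group}, arXiv:2605.15987.

\bibitem{CT} M. Colombo and R. Tione, \emph{On the commutativity of flows of rough vector fields}, J. Math. Pures Appl. 159 (2022).

\bibitem{CET} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).

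\bibitem{CDL} G. Crippa and C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008).

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{FPM} D. Feyel, A. de La Pradelle and G. Mokobodzki, \emph{A non-commutative sewing lemma}, Electron. Commun. Probab. 13 (2008).

\bibitem{Gub} M. Gubinelli, \emph{Controlling rough paths}, J. Funct. Anal. 216 (2004).

\bibitem{Haj} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996).

\bibitem{IL} T. Iwaniec and A. Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. 125 (1993).

\bibitem{MST} V. Magnani, E. Stepanov and D. Trevisan, \emph{A rough calculus approach to level sets in the Heisenberg group}, J. Lond. Math. Soc. 97 (2018).

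\bibitem{Mar} S. Mardare, \emph{On systems of first order linear partial differential equations with $L^p$ coefficients}, Adv. Differential Equations 12 (2007).

\bibitem{RS} F. Rampazzo and H. J. Sussmann, \emph{Commutators of flow maps of nonsmooth vector fields}, J. Differential Equations 232 (2007).

\bibitem{RZ} A. Rebucci and M. Zizza, preprint on the commutativity of flows of planar Sobolev vector fields (quoted from memory; not used in the proofs).

\bibitem{Reed} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics I: Functional Analysis}, Academic Press, 1980.

\bibitem{RST} C. Rigoni, E. Stepanov and D. Trevisan, \emph{Lie brackets of nonsmooth vector fields and commutation of flows}, J. Lond. Math. Soc. 106 (2022).

\bibitem{Sim} S. Simi\'c, \emph{Lipschitz distributions and Anosov flows}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem{ST} E. Stepanov and D. Trevisan, \emph{On exterior differential systems involving differentials of H\"older functions}, J. Differential Equations 337 (2022).

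\bibitem{Uhl} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).

\bibitem{Wer} J. Wermer, \emph{Polynomially convex hulls and analyticity}, Ark. Mat. 20 (1982).

\bibitem{Yao} L. Yao, \emph{The Frobenius theorem for log-Lipschitz subbundles}, J. Funct. Anal. (2023).

\end{thebibliography}

\end{document}
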